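\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\def\AA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\Acal{\mathcal{A}}
\def\Ecal{\mathcal{E}}
\def\Lcal{\mathcal{L}}
\def\Ncal{\mathcal{N}}
\def\Ocal{\mathcal{O}}
\def\Ucal{\mathcal{U}}
\def\Ycal{\mathcal{Y}}
\def\Jscr{\mathscr{J}}
\def\Sscr{\mathscr{S}}
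\def\cfr{\mathfrak{c}}
\def\gfr{\mathfrak{g}}
\def\hfr{\mathfrak{h}}
\def\mfr{\mathfrak{m}}
\def\nfr{\mathfrak{n}}
\def\pfr{\mathfrak{p}}
\def\ufr{\mathfrak{u}}
\def\ad{{\rm ad}}
\def\ab{{\rm ab}}
\def\der{{\rm der}}
\def\ssc{{\rm sc}}
\def\perf{{\rm perf}}
\def\Fr{{\rm Fr}}
\def\et{{\rm et}}

\title[The rigidity of central leaves and Igusa varieties]{The rigidity of central leaves and Igusa varieties in Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Margulis' superrigidity theorem for central leaves and their Igusa covers: if the adjoint group is simple and the Newton point has rank at least two, then every semisimple tame $\ell$-adic local system which is defined over a finite field comes from a representation of the group. At infinite level we prove a similar statement for abelian varieties, without any assumption on the rank. We deduce that an Igusa variety determines its adjoint group up to an inner twist at $p$ and $\infty$, and that in the Siegel case the dominant morphisms between these varieties are Hecke operators.
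\end{abstract}

\maketitle

\section{Introduction}

The almost product structure, which is due to Oort \cite{Oort} and Mantovan \cite{Man} in the PEL case and to Hamacher \cite{Ham} for Shimura varieties of Hodge type, divides a Newton stratum into two very different factors. The Rapoport-Zink space depends only on local data. The Igusa variety, a pro\'etale cover of a central leaf, carries all the global information. Its connected components and much of its cohomology are now understood in automorphic terms (\cite{CS}, \cite{KS}). Far less is known about it as an abstract variety. Which local systems does it carry? What are its automorphisms? Does it remember the group from which it was built?

For complex Shimura varieties such questions are answered by the rigidity theorems of Mostow and Margulis \cite{Mar}; the study of automorphisms at infinite level goes back to Piatetski-Shapiro and Shafarevich \cite{PS}. These results rest on the complex uniformisation, for which a central leaf has no substitute. Moreover, Mostow's theorem cannot hold verbatim: groups which differ at $p$ and $\infty$ may share their Igusa varieties, a phenomenon which underlies the geometric Jacquet-Langlands correspondences of Xiao and Zhu \cite{XZ} and of van Hoften and Sempliner \cite{vHS}. In this paper we show that central leaves and Igusa varieties are nevertheless rigid.

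Let $p>2$ and $\ell\neq p$ be primes and let $k=\overline{\FF}_p$. Let $\Sscr$ be the special fibre over $k$ of the canonical integral model of a Shimura variety of Hodge type, with group $G$ and small enough level which is hyperspecial at $p$. A Hodge embedding provides an abelian scheme $\Acal$ over $\Sscr$. We fix a nonempty Newton stratum, given by the $\sigma$-conjugacy class of an element $b$ with $\sigma$-centraliser $J_b$. \emph{We always assume that $G^\ad\neq1$ and that $b$ is non-basic in every $\QQ$-simple factor of $G^\ad$.} Let $(\Jscr_m)_{0\le m\le\infty}$ be the tower of Igusa varieties over a central leaf $C=\Jscr_0$ in this stratum, as in \cite{Ham}. We write $(-)^\perf$ for the perfection.

\subsection{Superrigidity at finite level}
Let $U$ be a connected open subvariety of $\Jscr_m$, where $m<\infty$. The Tate module of $\Acal$ defines $\rho_\ell\colon\pi_1(U)\to G(\QQ_\ell)$, which lifts on an open subgroup to the simply connected cover $G^\ssc$ of $G^\der$. We say that a lisse $\Qbar_\ell$-sheaf on $U$ \emph{comes from $G$} if its monodromy agrees with $r\circ\rho_\ell$ on an open subgroup of $\pi_1(U)$, for some algebraic representation $r$ of $G^\ssc$. A sheaf or a cover is \emph{tame} if its pullback to every smooth curve is tamely ramified at infinity.

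We define the \emph{rank} $\rk(b)$ as the $\QQ_p$-rank of $Z(J_b)/Z(G)$. This is the number of Frobenius orbits of simple roots which do not vanish on the dominant Newton point $\nu$. In the Siegel case it is the number of distinct slopes smaller than $\frac12$, so that all but $O(g^2)$ symmetric Newton polygons of height $2g$ have rank at least two.

\begin{theorem}\label{thm finite}
Assume that $G^\ad$ is $\QQ$-simple and that $\rk(b)\geq 2$. Let $V$ be a connected component of $\Jscr_m$, where $0\le m<\infty$. Then every semisimple tame lisse $\Qbar_\ell$-sheaf on a model of $V$ over a finite field comes from $G$.
\end{theorem}

The assumptions on $G$ and $b$ cannot be omitted, as the ordinary loci of modular curves and of their products show. Neither can tameness, since one may pull back wild sheaves along a non-constant function $V\to\AA^1$.

\subsection{Superrigidity at infinite level}
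For the full Igusa tower no assumption on the rank is needed, and the result is birational.

\begin{theorem}\label{thm infinite}
Let $B$ be an abelian variety over the function field of a connected component of $\Jscr_\infty^\perf$. If $B[p^\infty]$ is isogenous to a constant Barsotti-Tate group, then the rational Tate module $V_\ell B$ comes from $G$.
\end{theorem}

Here it is understood that a Frobenius twist of $B$ is spread out over an open subvariety of some $\Jscr_m$ with $m<\infty$.

\subsection{Morphisms between Igusa varieties}
Now consider two sets of data as above, distinguished by an index $i=1,2$.

\begin{theorem}\label{thm morphisms}
Let $f$ be a map from $V_1$ to $V_2$ over $k$ of one of the following kinds.
\begin{enumerate}[(a)]
\item $V_1$ is the perfection of a connected tame finite \'etale cover of a component of $\Jscr_{1,m_1}$, $V_2$ is a component of $\Jscr_{2,m_2}^\perf$, where $m_1,m_2<\infty$, and $f$ is a dominant morphism. Moreover $G_1^\ad$ is $\QQ$-simple and $\rk(b_1)\geq2$.
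\item $V_i$ is a component of $\Jscr_{i,\infty}^\perf$ and $f$ is a dominant rational map.
\end{enumerate}
Then the following assertions hold.
\begin{enumerate}[(1)]
\item The map $f$ determines a conjugacy class $\theta$ of surjections $G^\ad_{1,\Qbar}\to G^\ad_{2,\Qbar}$ which is defined over $\QQ$. It has a representative over $\QQ_\ell$ for every $\ell\neq p$, and a representative over $W(k)[\frac1p]$ which intertwines $\Ad(b_1)\sigma$ and $\Ad(b_2)\sigma$. It consists of isomorphisms if $f$ is birational or if $G_1^\ad$ is $\QQ$-simple.
\item If the two Shimura data and their Hodge embeddings coincide and $\theta$ is the class of the identity, then $f^\ast\Acal_2$ and $\Acal_1$ are isogenous at the geometric generic point.
\item If both data are Siegel data, then the dimensions and Newton polygons of $\Acal_1$ and $\Acal_2$ agree and $f$ is a Hecke operator, i.e.\ it is induced by an element of $\GSp_{2g}(\AA_f^p)\times J_b(\QQ_p)$.
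\end{enumerate}
\end{theorem}

Thus isomorphic Igusa varieties belong to adjoint groups which are inner forms of each other, agree away from $p$ and $\infty$, and have the same isocrystal at $p$. In the Siegel case, all birational automorphisms of a component of $\Jscr_\infty^\perf$ are Hecke operators, and so are all automorphisms and all tame finite \'etale self-correspondences of a central leaf of rank at least two. We do not prove that every $\theta$ as in (1) arises from a morphism, and we obtain nothing at finite level when $\rk(b)=1$.

Theorem~\ref{thm finite} is proved entirely in characteristic $p$. The centre of $J_b(\QQ_p)$ acts on $\Jscr_m^\perf$ by partial Frobenius maps, and by Deligne's finiteness theorem a tame sheaf is periodic under them. Its crystalline companion then gives a Serre-Tate coordinate which is equivariant for a group $\ZZ^2$ fixing a point. Some element of $\ZZ^2$ acts on this coordinate by a $p$-adic unit, and we use it to show that the coordinate vanishes unless the sheaf is related to $\Acal$.

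The use of an element on a wall is borrowed from the theory of higher rank abelian actions \cite{KaSp}. Lemma~\ref{lem Chai} is a form of Chai's rigidity theorem \cite{Chai} and is proved by his method; Proposition~\ref{prop local} is a relative, for unbounded groups, of the orbital rigidity theorem of Chai and Oort used in \cite{DvH}. Theorem~\ref{thm infinite} rests instead on $p$-adic transcendence, in the spirit of Serre's work on locally algebraic representations \cite{Serre}.

Section~\ref{sect background} collects the facts about Igusa varieties which we need. The local rigidity statement is established in section~\ref{sect local}. The three theorems are then proved in sections~\ref{sect finite}, \ref{sect infinite} and \ref{sect morphisms}, respectively.

\section{Igusa varieties of Hodge type}\label{sect background}

We put $L=W(k)[\frac1p]$, $Z=Z(G)$ and $\gfr=\Lie G^\der$. The level is taken so small that $\Acal$ has a full level $n$ structure for some $n\geq3$ prime to $p$. In particular $V_\ell\Acal$ is tame. A subscript $0$ on a variety denotes a model over a finite field $\FF_q$.

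\subsection{The Igusa tower}
As in \cite{Ham}, we choose $b$ such that its Barsotti-Tate group $X_b$ is completely slope divisible. Let $\Gamma_b\subset J_b(\QQ_p)$ be the group of automorphisms of $X_b$ which preserve the crystalline Tate tensors. By \cite[\S~4.1, \S~4.4]{Ham}, $\Jscr_\infty^\perf\to C^\perf$ is the $\Gamma_b$-torsor of tensor preserving isomorphisms $j\colon X_b\to\Acal[p^\infty]$. For $m<\infty$, the variety $\Jscr_m$ is finite \'etale over the smooth variety $C$, and $\Jscr_m^\perf$ is the quotient of $\Jscr_\infty^\perf$ by an open subgroup of $\Gamma_b$.

The action of $\Gamma_b$ extends to $J_b(\QQ_p)$. An element $g$ acts by modifying $\Acal$, so it comes with a quasi-isogeny between $\Acal$ and $g^\ast\Acal$ which preserves the crystalline and $\ell$-adic tensors and induces $g$ on $X_b$. If $g$ is central, then the action and the quasi-isogeny descend to $\Jscr_m^\perf$.

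For a point $x$ of $\Sscr$ defined over $\FF_q$, let $I_x$ be the $\QQ$-group of tensor preserving self-quasi-isogenies of $\Acal_x$ over $k$. It contains the Frobenius endomorphism.

\begin{proposition}[{\cite[\S~2.3]{Kisin}}]\label{prop Kisin}
There is $\gamma_x\in G(\QQ)$ which is geometrically conjugate to the crystalline Frobenius of $x$ and to its $\ell$-adic Frobenius for every $\ell\ne p$. Suppose that no root takes a root of unity as its value on $\gamma_x$. Then $I_x$ is isomorphic to the maximal torus $T_x\subset G$ containing $\gamma_x$, and $I_{x,\QQ_p}$ is a maximal torus of $J_b$, compatibly with the embeddings of $Z$.
\end{proposition}

\subsection{Monodromy}
Let $U$ be a smooth connected variety over $k$ and $\Lcal$ a semisimple lisse $\Qbar_\ell$-sheaf on $U_0$. We denote by $\hfr_\ell(\Lcal)$ the Lie algebra of the Zariski closure of the image of $\pi_1(U)$. It is semisimple by \cite[1.3.9]{WeilII} and is normalised by $\pi_1(U_0)$. For an abelian scheme $D$ over $U_0$, Zarhin's theorem \cite{Zar} says that $V_\ell D$ is semisimple and determines $D$ up to isogeny. We write $\hfr_\ell(D)$ for $\hfr_\ell(V_\ell D)$; it is defined over $\QQ_\ell$.

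\begin{proposition}\label{prop big}
Let $V$ be a component of $\Jscr_m$, $m<\infty$, and $\Sigma$ a finite set of primes different from $p$. The image of $\pi_1(V)$ in $\prod_{\ell\in\Sigma}G(\QQ_\ell)$ contains an open subgroup of $\prod_{\ell\in\Sigma}G^\der(\QQ_\ell)$. In particular $\hfr_\ell(\Acal)=\gfr_{\QQ_\ell}$.
\end{proposition}
\begin{proof}
By \cite[Thm.~A]{KS}, only one-dimensional automorphic representations contribute to $H^0$ of the Igusa variety with infinite level at all primes. Hence $G^\ssc(\AA_f^p)$ stabilises each of its connected components.
\end{proof}

Consequently, $\Lcal$ comes from $G$ if and only if the surjection $\hfr_\ell(V_\ell\Acal\oplus\Lcal)\to\hfr_\ell(\Acal)$ is injective. We will often use that the roots of unity of bounded degree over $\QQ_\ell$ have bounded order.

\subsection{Formal neighbourhoods}\label{ss formal}
Let $x\in C(k)$. We choose a point of $\Jscr_\infty$ over $x$, which identifies $\Acal_x[p^\infty]$ with $X_b$. Let $C_x^\wedge$ be the formal neighbourhood of $x$ and let $R$ be the $\mfr_x$-adic completion of the perfection of $\Ocal(C_x^\wedge)$. Over $R$ we have the isomorphism $j$. Over each $R/\mfr_x^nR$ we also have the unique quasi-isogeny $\rho\colon X_b\to\Acal[p^\infty]$ which is the identity modulo $\mfr_xR$. We compare them by the self-quasi-isogeny $j^{-1}\rho$ of $X_b$.

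Let $\ufr\subset\gfr_L$ be the part of negative slope for $\Ad(b)\sigma$. Its slopes lie in $[-1,0)$, so it is the covariant isocrystal of a connected Barsotti-Tate group, in the normalisation of \cite{CS}. We denote the universal cover of this group by $\tilde\ufr$. Recall that the universal cover $\tilde X=\varprojlim_pX$ of a Barsotti-Tate group $X$ depends only on its isogeny class, that $\tilde X\to X$ is an fpqc torsor under the Tate module $T_pX$, and that $\tilde X(S)=T_pX(S)[\frac1p]$ for every $k$-algebra $S$.

\begin{proposition}[{\cite[\S~4.2]{CS}, \cite[\S~3--5]{Kim}, see also \cite{DvH}}]\label{prop formal}
The sheaf $\tilde\ufr$ is a nilpotent Lie subalgebra of $\underline{\End}(X_b)[\frac1p]$, compatibly with the bracket of $\ufr$ and the action of $J_b(\QQ_p)$. The group $\Ucal=\exp\tilde\ufr$ is the identity component of the formal group of tensor preserving self-quasi-isogenies of $X_b$, and $j^{-1}\rho$ defines an isomorphism $\Spf R\cong\Ucal$.
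\end{proposition}

The projection $\Ucal\to C_x^\wedge$ sends $u$ to the deformation given by $X_b$ with the rigidification $u$. It is therefore invariant under left multiplication by
\[
 \Ucal^+:=\Ucal\cap\underline{\Aut}(X_b),
\]
and $\Ucal^+=\Spec R/\mfr_xR$ is its fibre over $x$.

\begin{lemma}\label{lem equivariance}
Let $\varphi$ be an automorphism of $\Spf R$ over $k$ and $\iota\colon\Acal\to\varphi^\ast\Acal$ a quasi-isogeny over $R$, whose closed fibre induces $a\in J_b(\QQ_p)$. Then $\varphi$ acts on $\Ucal$ by $u\mapsto aua^{-1}$.
\end{lemma}
\begin{proof}
We have $\varphi^\ast\rho=\iota\rho a^{-1}$ by the rigidity of quasi-isogenies. We also have $\varphi^\ast j=\iota ja^{-1}$, since a homomorphism of constant Barsotti-Tate groups over the domain $R$ is determined by its closed fibre (\cite[\S~3.2]{Ham}).
\end{proof}

\section{Rigidity in the formal neighbourhood}\label{sect local}

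\subsection{Maps between Barsotti-Tate groups}
We regard connected Barsotti-Tate groups over $k$ as formal groups. We call such a group \emph{standard} if it has coordinates in which some power of $[p]$ is given by $x\mapsto x^{p^r}$. Every connected isoclinic group is isogenous to a standard one. The eigenvalues of a self-quasi-isogeny are by definition those on the covariant isocrystal.

\begin{lemma}\label{lem Chai}
Let $X$ and $H$ be standard, $a\in\Aut(X)$ and $a'\in\Aut(H)$. Assume that no eigenvalue of $a$ is a root of unity.
\begin{enumerate}[(1)]
\item Every $a$-invariant function on $X$ is constant.
\item Every morphism of formal $k$-schemes $f\colon X\to H$ with $f\circ a=a'\circ f$ is a homomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x,y$ be two tuples of variables of the same length and $0\neq\Phi\in k[\![x,y]\!]$. Let $\mu$ be the order of $\Phi$ in $y$, and $e$ the order in $x$ of its part of degree $\mu$ in $y$. For $Q>e$ the monomials $x^{I+QJ}$ with $|I|=e$ and $|J|=\mu$ are distinct, hence
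\begin{equation}\label{eq order}
 \ord\Phi(x,x^Q)=\mu Q+e<(\mu+1)Q.
\end{equation}
The same holds for $H$-valued series, whose order is the minimum over their coordinates.

After passing to powers we have $a=\exp\xi$ and $a'=\exp\xi'$, with $\xi\in p\End(X)$ an isogeny and $\xi'\in p\End(H)$. Choose $s$ such that $[p^s]$ is $x\mapsto x^{p^r}$ on $X$ and $x\mapsto x^{p^{r'}}$ on $H$. Put $N=p^{sn}$, $Q=p^{rn}$ and $Q'=p^{r'n}$. As $a^N\equiv1+N\xi$ modulo $N^2$, we have
\[
 a^N(x)\equiv x+_X\xi(x^Q)\pmod{(x)^{Q^2}}.
\]
If $f$ is a non-constant function or a non-zero morphism to $H$, the series $D(x,y)=f(x+_X\xi y)-f(x)$ is non-zero and has order $\mu\geq1$ in $y$. By \eqref{eq order}, $f\circ a^N-f$ has order $\mu Q+e$ for large $n$. This proves (1).

In the situation of (2), $a'^N-1$ is the product of $N\xi'$ and an automorphism. Thus $f\circ a^N-f$ has order $Q'\ord(\xi'f)$, and letting $n$ grow we find $Q=Q'$. Suppose that $\Phi=D(x,y)-\xi'f(y)$ is non-zero, of order $\mu'$ in $y$. We choose $n$ large and such that the coefficients of $\xi'f$ in degree at most $\mu'$ lie in $\FF_Q$. Then modulo $(x)^{(\mu'+1)Q}$ we have
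\[
 D(x,x^Q)\equiv(a'^N-1)f(x)\equiv(\xi'f(x))^Q\equiv\xi'f(x^Q),
\]
contradicting \eqref{eq order}. So $f(x+\xi y)=f(x)+\xi'f(y)$. Putting $x=0$ gives $\xi'f(y)=f(\xi y)$. Since $\xi$ is faithfully flat, $f$ is additive.
\end{proof}

\subsection{Equivariant coordinates on a central leaf}
Let $H$ be a connected Barsotti-Tate group over $k$. As $R$ is perfect, $H(R)=\tilde H(R)$ is a $\QQ_p$-vector space on which the self-quasi-isogenies of $H$ act. We view a morphism $f\colon C_x^\wedge\to H$ as an element of this space, or as a morphism $\Ucal\to H$ which is left invariant under $\Ucal^+$.

\begin{proposition}\label{prop local}
Let $a,\pi\in J_b(\QQ_p)$ commute. Let $H$ be connected and isoclinic, with commuting self-quasi-isogenies $a',\pi'$ such that the eigenvalues of $\pi'$ all have the same non-zero valuation. Assume that
\begin{enumerate}[(a)]
\item for $n\neq0$ and any $n'$, no eigenvalue of $a^n\pi^{n'}$ on $\ufr$ is a root of unity, and
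\item no eigenvalue of $\pi$ on $\ufr$ is an eigenvalue of $\pi'$.
\end{enumerate}
If $f\colon C_x^\wedge\to H$ satisfies $f(aua^{-1})=a'f(u)$ and $f(\pi u\pi^{-1})=\pi'f(u)$ in $H(R)$, then $f=0$.
\end{proposition}
\begin{proof}
We may compose $f$ with isogenies and treat direct summands separately. So we assume that $H$ is standard and that all eigenvalues of $a'$ have the same valuation. Replacing $(a,a')$ by $(a^n\pi^{n'},a'^n\pi'^{n'})$ for suitable $n>0$ and $n'$, we may then assume that $a'$ is an automorphism of $H$.

We decompose $\ufr=\bigoplus_{\lambda,s}\ufr_\lambda^s$, where $\ufr_\lambda^s$ has slope $-\lambda$ and the eigenvalues of $a$ on it have valuation $s$. The bracket adds both indices. Put $\Ucal^0=\exp\bigoplus_\lambda\tilde\ufr^0_\lambda$.

Let $z$ be a point of $\tilde\ufr_\lambda^s$ with values in a $k$-algebra, where $s\ne0$. For a suitable $n\in\ZZ$, the point $\Ad(a^n)z$ is an endomorphism of $X_b$ divisible by a large power of $p$, so that $a^n\exp(z)a^{-n}\in\Ucal^+$. As $a'$ is an automorphism, it follows that $f(\exp(z)u)=f(u)$. By induction along the slope filtration, every point of $\Ucal$ is a product of such elements $\exp(z)$, followed by a point of $\Ucal^0$. It remains to show that $f$ vanishes on $\Ucal^0$.

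Let $\Ucal^0_{\geq\lambda}$ and $\Ucal^0_{>\lambda}$ be the normal subgroups of $\Ucal^0$ defined by the index $\lambda$. We prove by descending induction that $f|_{\Ucal^0}$ is left invariant under $\Ucal^0_{\geq\lambda}$. So assume invariance under $\Ucal^0_{>\lambda}$. Choose a standard group $X$ with $\tilde X=\tilde\ufr^0_\lambda$ and $\exp(T_pX)\subset\Ucal^+$. After passing to a power, $a$ is an automorphism of $X$. Consider
\[
 F(z,u)=f(\exp(z)u)-f(u),\qquad z\in\tilde X,\ u\in\Ucal^0.
\]
Modulo $\Ucal^0_{>\lambda}$, the exponential is a homomorphism from $\tilde X$ to the centre of $\Ucal^0$. Hence $F$ descends to a morphism $X\times\Ucal^0\to H$ and satisfies
\begin{equation}\label{eq invariance}
 F(z,tu)=F(z,u)\quad\text{for }t\in\Ucal^0\cap\Ucal^+.
\end{equation}
By (a) and Lemma~\ref{lem Chai}(2), $F(\cdot,1)$ is a homomorphism. It intertwines $\pi$ and $\pi'$, so it is zero by (b).

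Let $I=\mfr_x\Ocal(\Ucal^0)$. This is a finitely generated ideal of definition, and it cuts out $\Ucal^0\cap\Ucal^+$. By \eqref{eq invariance} the coordinates of $F$, as power series in $z$, have coefficients in $I$. Fix $n$ and let $u$ be the tautological point of $\Ucal^0$ over $S=\Ocal(\Ucal^0)/I^n$. Take $N$ sufficiently divisible. Then $a^Nua^{-N}u^{-1}\in\Ucal^+(S)$, because $\Ad(a^N)$ is $p$-adically close to the identity on $\bigoplus_\lambda\ufr^0_\lambda$. Also $a'^N$ fixes $F(z,u)$, because a power of $p$ kills the points of $H$ whose coordinates lie in a given nilpotent ideal. Therefore
\[
 F(a^Nz,u)=F(a^Nz,a^Nua^{-N})=a'^NF(z,u)=F(z,u).
\]
Applying $k$-linear forms $S\to k$ to the coefficients and using Lemma~\ref{lem Chai}(1), we get $F(z,u)=F(0,u)=0$. As $n$ was arbitrary, $F=0$. This completes the induction.
\end{proof}

\section{Superrigidity at finite level}\label{sect finite}

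In this section $G^\ad$ is $\QQ$-simple and $V$ is a connected component of $\Jscr_m$ with $m<\infty$.

\subsection{Points with generic Frobenius}
The following lemma uses the method of Prasad and Rapinchuk \cite{PR}.

\begin{lemma}\label{lem generic}
Let $U_0\subset V_0$ be a dense open subvariety and $\Ncal$ a lisse $\Qbar_\ell$-sheaf on $V_0$. Assume that the Zariski closure of the image of $\pi_1(V)$ in $G^\ad\times{\rm GL}(\Ncal)$ contains $G^\ad\times\{1\}$. Then there is a closed point $x\in U_0$ with the following properties.
\begin{enumerate}[(a)]
\item If $\alpha$ is a root and $\beta,\beta'$ are Frobenius eigenvalues of $\Ncal$ at $x$, then $\alpha(\gamma_x)\beta'/\beta$ is not a root of unity.
\item The Galois module $X^\ast(T_x/Z)\otimes\QQ$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the absolute Weyl group. For each conjugacy class $w$ in $W$ choose a different prime $\ell_w\neq p$ at which $G$ splits, and an embedding $\Qbar\to\Qbar_{\ell_w}$. The strongly regular elements of $G(\QQ_{\ell_w})$ whose centraliser is an unramified torus of type $w$ form an open set, which meets every open subgroup of $G^\der(\QQ_{\ell_w})$. Let $\Omega_1\subset\pi_1(U_0)$ be the intersection of the preimages of these sets. By Proposition~\ref{prop big} it meets every open subgroup of $\pi_1(U)$.

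Let $\Omega_2\subset\pi_1(U_0)$ be the set of elements which satisfy the condition in (a). As only roots of unity of bounded order can occur, it is defined by the non-vanishing of a regular function on $G^\ad\times{\rm GL}(\Ncal)$. This function is non-zero on $G^\ad\times\{1\}$. Hence $\Omega_2$ is open, and it is dense in any open subgroup of $\pi_1(U)$ whose image has connected Zariski closure. Thus $\Omega_1\cap\Omega_2\ne\emptyset$, and by Chebotarev's theorem it contains the Frobenius of a closed point $x$.

This point satisfies (a), so $T_x$ is defined. The elements of $W$ which are induced by the Galois action on $X^\ast(T_x)$ form a subgroup meeting every conjugacy class, that is, all of $W$. Since the Galois group permutes the irreducible components of the root system transitively, (b) follows.
\end{proof}

\subsection{Companions}
We recall the results about $\ell$-adic sheaves on which the proof depends. The last part rests on the work of Abe \cite{Abe} and, in higher dimension, on Kedlaya's preprint \cite{Ked2}.

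\begin{theorem}\label{thm companions}
Let $V_0$ be a smooth connected variety over $\FF_q$.
\begin{enumerate}[(1)]
\item Up to twist by characters of ${\rm Gal}(k/\FF_q)$, there are only finitely many irreducible tame lisse $\Qbar_\ell$-sheaves of given rank on $V_0$ \textup{(Deligne, see \cite[Thm.~1.1]{EK})}.
\item Let $\Ncal$ be an irreducible lisse $\Qbar_\ell$-sheaf with determinant of finite order. Its Frobenius eigenvalues are algebraic and have absolute value $1$ at every place not above $p$ \textup{(\cite[Prop.~VII.7]{Laf})}.
\item For $\Ncal$ as in \textup{(2)} and every embedding $\Qbar\to\Qbar_p$, there is an overconvergent $F$-isocrystal on $V_0$ with coefficients in $\Qbar_p$ which has the same Frobenius eigenvalues as $\Ncal$. It is irreducible and unique up to isomorphism.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm finite}}
Let $\Lcal$ be as in the theorem and suppose that the kernel $\nfr$ of $\hfr_\ell(V_\ell\Acal\oplus\Lcal)\to\hfr_\ell(\Acal)$ is non-zero.

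\emph{Step 1: a partial Frobenius.} Since $\rk(b)\geq2$, there is a cocharacter $\delta$ of $Z(J_b)$ over $\QQ_p$ such that $\delta$ and $\nu$ are linearly independent modulo the cocharacters of $Z$. After replacing $\delta$ by a multiple, $\delta(p)$ induces an automorphism $\varphi$ of $V^\perf$. Denote by $\Fr$ the $q$-Frobenius endomorphism of $V_0$ and its $k$-linear extension. Enlarging $q$, we may assume that $\varphi\circ\Fr$ is the perfection of a universal homeomorphism $\psi\colon V_0\to V_0$ over $\FF_q$.

The semisimple Lie algebra $\nfr$ is a lisse subsheaf of $\End(\Lcal)$ on $V_0$, hence tame. Let $\Ncal\subset\nfr$ be the sum of one $\pi_1(V_0)$-orbit of simple ideals. It is irreducible, and it is orthogonal for the Killing form. The ideal complementary to $\nfr$ acts trivially on it, so Lemma~\ref{lem generic} applies to $\Ncal$. By Theorem~\ref{thm companions}(1), there are only finitely many irreducible tame sheaves of the same rank whose determinant has order at most two. They are permuted by $\psi^\ast$. Thus $\psi^{n\ast}\Ncal\cong\Ncal$ for some $n\geq1$.

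\emph{Step 2: a Barsotti-Tate group.} If all Frobenius eigenvalues of $\Ncal$ were roots of unity, they would have bounded order. By Chebotarev's theorem this is impossible, since the monodromy group contains a non-trivial torus. By Theorem~\ref{thm companions}(2) and Kronecker's theorem, $\Ncal$ therefore has a crystalline companion $M$ with a non-zero slope at some point. Its slopes add up to zero, so $M$ is not isoclinic there, and hence not at the generic point. By uniqueness, $\psi^{n\ast}M\cong M$. We regard $M$ as an $F$-isocrystal with an action of a finite extension $E$ of $\QQ_p$ over which this isomorphism is defined.

On a dense affine open $U_0\subset V_0$, the convergent $F$-isocrystal underlying $M$ has a slope filtration $M_\bullet$. This filtration does not split, because restriction to convergent $F$-isocrystals on $U_0$ is fully faithful (\cite[Thm.~5.3]{Ked1}). Choose $i<i'$ with $i'-i$ minimal such that the filtration on $M_{i'}/M_{i-1}$ does not split. By minimality, the graded pieces strictly between $i$ and $i'$ form a canonical direct summand of $M_{i'}/M_{i-1}$. The quotient $\Ecal$ by this summand is a non-split extension of two isoclinic objects, and it depends functorially on $M$.

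The consecutive generic slopes of an indecomposable $F$-isocrystal differ by at most $1$ (\cite[Thm.~1.1.5]{DK}), so the two slopes of $\Ecal$ differ by some $\lambda\in(0,1]$. We tensor $\Ecal$ with a constant isocrystal on which a power of $F$ is a power of $p$, so that the slopes become $0$ and $\lambda$. The extension remains non-split. After shrinking $U_0$, it is the Dieudonn\'e isocrystal of a Barsotti-Tate group $\Ycal$ over $U_0$ (\cite{dJ}, see \cite[Lemma~5.8]{KP}), which we may take to be completely slope divisible (\cite{OZ}). By full faithfulness of the Dieudonn\'e functor, $E$ acts on $\Ycal$ up to isogeny, there is an $E$-linear quasi-isogeny $\Ycal\to\psi^{n\ast}\Ycal$ over $U_0\cap\psi^{-n}U_0$, and the connected-\'etale sequence
\begin{equation}\label{eq sequence}
 0\to\Ycal^0\to\Ycal\to\Ycal^\et\to0
\end{equation}
does not split.

\emph{Step 3: the Serre-Tate coordinate.} Choose $x\in U(k)$ over a closed point as in Lemma~\ref{lem generic}. It is periodic under $\varphi$. Replacing $(\varphi,q)$ by $(\varphi^N,q^N)$ for a suitable multiple $N$ of $n$, we may assume that $n=1$, that $x$ is $\FF_q$-rational and that $\varphi(x)=x$. We identify $V_x^\wedge$ with $C_x^\wedge$.

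Over $C_x^\wedge$ the isoclinic completely slope divisible groups $\Ycal^0$ and $\Ycal^\et$ are canonically constant (\cite[\S~1]{OZ}). So \eqref{eq sequence} is classified by its Serre-Tate coordinate
\[
 f\colon C_x^\wedge\to\Hom(T_p\Ycal_x^\et,\Ycal_x^0).
\]
We claim that $f\ne0$. Otherwise \eqref{eq sequence} splits over $\hat\Ocal=\Ocal(C_x^\wedge)$. It also splits over the perfection of $\Ocal=\Ocal(U_0)$, and splittings over reduced rings are unique. So the splitting is defined over $\hat\Ocal\cap\Ocal^\perf$. This ring equals $\Ocal$, since a function which is a $p$-th power in $\hat\Ocal$ has vanishing differential. This contradicts Step~2.

As the extension is $E$-linear, a $p$-power multiple of $f$ factors through the isogeny summand $H$ of $E$-linear homomorphisms. We replace $f$ by this multiple. The Frobenius isogeny $\Ycal\to\Fr^\ast\Ycal$ and the quasi-isogeny $\Ycal\to\psi^\ast\Ycal$ induce at $x$ self-quasi-isogenies of $H$, which we denote by $\pi'$ and $a'\pi'$. They commute, because the second one is defined over $\FF_q$. The functoriality of the Serre-Tate coordinate gives
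\[
 f\circ\Fr=\pi'f,\qquad f\circ\varphi=a'f\qquad\text{in }H(R).
\]
The eigenvalues of $\pi'$ have the valuation of $q^\lambda$. Up to roots of unity, they are Galois conjugates of quotients $\beta/\beta'$ of two Frobenius eigenvalues of $\Ncal$ at $x$.

\emph{Step 4: conclusion.} The quasi-isogenies $\Acal\to\Fr^\ast\Acal$ and $\Acal\to\varphi^\ast\Acal$ specialise to elements $\pi,a\in I_x(\QQ)=T_x(\QQ)$. By Lemma~\ref{lem equivariance}, $\Fr$ and $\varphi$ act on $\Ucal$ by conjugation with $\pi$ and $a$. We check the two conditions of Proposition~\ref{prop local}.

The eigenvalues of $\pi$ on $\ufr$ belong to the Galois stable set of numbers $\alpha(\gamma_x)$. So condition (b) follows from Lemma~\ref{lem generic}(a).

Suppose that $c=a^n\pi^{n'}$, with $n\ne0$, has an eigenvalue on $\ufr$ which is a root of unity. The characters of $T_x/Z$ whose value on $c$ is a root of unity then form a non-zero Galois stable subgroup. By Lemma~\ref{lem generic}(b), $c$ has finite order modulo $Z$. On the other hand, up to elements of the maximal compact subgroup of $T_x(\QQ_p)$, the elements $a$ and $\pi$ are the values at $p$ of non-zero multiples of $\delta$ and $\nu$. By the choice of $\delta$, the powers of $c$ are unbounded modulo $Z$. This contradiction proves condition (a).

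Proposition~\ref{prop local} now gives $f=0$, contrary to Step~3. Hence $\nfr=0$. \qed

\section{Superrigidity at infinite level}\label{sect infinite}

A relation between two Igusa towers is a priori only $p$-adic analytic: for two ordinary elliptic curves, one unit root character might be an irrational power of the other. We exclude this by a transcendence argument.

\subsection{Logarithms of algebraic points}
Fix an embedding $\Qbar\to\Qbar_p$ and let $\log$ be the $p$-adic logarithm with $\log p=0$. By a theorem of Waldschmidt \cite{Wal}, a $d\times l$ matrix whose entries are $\QQ$-linearly independent logarithms of algebraic numbers has rank at least $dl/(d+l)$.

\begin{lemma}\label{lem Waldschmidt}
Let $T$ be a split torus and $\Lambda\subset T(\Qbar)$ a subgroup such that $\log\Lambda$ lies in a hyperplane of $\Lie T_{\Qbar_p}$. Then $\chi(\Lambda)$ has finite rank for some non-trivial character $\chi$ of $T$.
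\end{lemma}
\begin{proof}
Assume the contrary. Let $d=\dim T$ and let $P\subset\Qbar_p^d$ be the $\QQ$-span of $\log\Lambda$. Then $\chi(P)$ has infinite dimension for each non-zero $\chi\in\QQ^d$. Given a finite-dimensional $\QQ$-subspace $S\subset\Qbar_p$, choose $v\in P$ such that the map
\[
 e_v\colon\QQ^d\to\Qbar_p/S,\qquad\chi\mapsto\chi(v)
\]
has maximal rank. Let $\chi\in\ker e_v$ and $v'\in P$. Then $\chi(v')$ lies in the image of $e_v$, as otherwise $e_{v+tv'}$ would have larger rank for general $t\in\QQ$. Hence $\chi=0$, so the coordinates of $v$ are linearly independent modulo $S$.

By induction we find $v_1,\dots,v_l\in P$ whose $dl$ coordinates are linearly independent over $\QQ$. For $l>d(d-1)$ they span $\Qbar_p^d$ by Waldschmidt's theorem, a contradiction.
\end{proof}

\subsection{The rank of the Igusa monodromy}
Let $U$ be smooth and connected and let $D$ be an abelian scheme over $U_0$ with constant Newton polygon. We assume that $q^\lambda\in\ZZ$ for all its slopes $\lambda$. Dividing the $q$-Frobenius by $q^\lambda$ on the graded piece of slope $\lambda$ of its Dieudonn\'e isocrystal, we obtain a unit root object and hence a continuous representation $\rho_{D,p}$ of $\pi_1(U_0)$ (see \cite[\S~3, \S~4]{Ked1}). We regard it as $\QQ_p$-linear.

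The Frobenius of a closed point $x$ acts semisimply. Its eigenvalues are the Weil numbers of $D_x$ divided by powers of $p$, each repeated $[\FF_q:\FF_p]$ times. On $\pi_1(U)$, the representation $\rho_{D,p}$ has the same kernel as the monodromy of the torsor of quasi-isogenies between $D[p^\infty]$ and a constant group over $U^\perf$. Let $\pfr(D)$ be the Lie algebra of the $p$-adic Lie group
\[
 {\rm im}\bigl((\rho_{D,p},\deg)\colon\pi_1(U_0)\to{\rm GL}_N(\QQ_p)\times\ZZ_p\bigr).
\]
The rank of a Lie algebra is the dimension of its Cartan subalgebras.

\begin{proposition}\label{prop rank}
We have $\rk\pfr(D)=\rk\hfr_\ell(D)+1$.
\end{proposition}
\begin{proof}
After passing to a finite \'etale cover, the arithmetic $\ell$-adic monodromy group of $D$ is connected and reductive, and its derived group is the geometric monodromy group. Let $T'$ be a maximal torus of the former and $T$ its intersection with the latter. We diagonalise them and regard them as split tori over $\QQ$. The Frobenius of a closed point $x$ is conjugate to some $t_x\in T'(\Qbar)$, whose image in $T'/T$ is $c^{\deg x}$ with $c$ independent of $x$. So the vectors $v_x=(\log t_x,\deg x)$ lie in the space
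\[
 P=\{(v,n)\in\Lie T'_{\Qbar_p}\times\Qbar_p\mid v\equiv n\log c\bmod\Lie T_{\Qbar_p}\},
\]
which has dimension $\rk\hfr_\ell(D)+1$.

By Chebotarev's theorem the logarithms of Frobenius elements are Zariski dense in $\pfr(D)$, so its general element is semisimple. The conjugates of a Cartan subalgebra $\cfr\subset\pfr(D)_{\Qbar_p}$ are dense. Hence the general element of the nilpotent algebra $\cfr$ is semisimple, and $\cfr$ is diagonalisable. It follows that the vectors formed by the eigenvalues and the last coordinate of the elements of $\pfr(D)_{\Qbar_p}$ fill out a finite union of linear spaces of dimension $\dim\cfr$. The vectors $v_x$, with their entries repeated and permuted, are dense in this union. Thus $\dim\cfr\le\dim P$. If the inequality is strict, then all $v_x$ lie in finitely many hyperplanes of $P$. We show that this is impossible.

Let $\Sigma$ be the set of closed points $x$ for which $v_x$ lies in a given hyperplane, and assume $\Sigma\neq\emptyset$. Then the hyperplane does not contain $\Lie T\times\{0\}$. We apply Lemma~\ref{lem Waldschmidt} to the group of products $\prod_{x\in\Sigma}t_x^{n_x}$ with $\sum n_x\deg x=0$. It gives a character $\chi$ of $T'$, non-trivial on $T$, such that the $\chi(t_x)$ with $x\in\Sigma$ generate a group of finite rank.

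The elements $\chi(t_x)^{1/\deg x}$ therefore lie in $F^\times\otimes\QQ$ for one number field $F$. They are units away from $p$, their archimedean absolute values are fixed, and their valuations above $p$ take finitely many values, as there are finitely many possible slopes. By Kronecker's theorem they form a finite set. So $\chi(t_x)=\zeta_x\beta^{\deg x}$, where $\beta$ belongs to a finite set of algebraic $\ell$-adic units and $\zeta_x$ is a root of unity of bounded order.

Altogether, there are finitely many pairs $(\chi,\beta)$, with $\chi$ non-trivial on $T$, such that
\[
 \prod_{(\chi,\beta)}\ \prod_{w}\bigl(\chi(wt_x)-\beta^{\deg x}\bigr)=0
\]
for all $x$, where $w$ runs through the Weyl group of $T'$. The left hand side is the value at the Frobenius of $x$ of a continuous class function on $\pi_1(U_0)$, which must vanish identically. Restricting it to $\pi_1(U)$, we find that $\prod(\chi(wt)-1)$ vanishes on $T$. This is absurd.
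\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm infinite}]
We may assume that $B$ is an abelian scheme with constant Newton polygon over $U_0$, where $U\subset\Jscr_m$ is connected and open and $m<\infty$. The hypothesis says that $\rho_{B,p}$ is trivial on $\pi_1(U)\cap\ker\rho_{\Acal,p}$. The quotient of $\ker(\rho_{\Acal,p},\deg)$ by this subgroup has order prime to $p$, so its image under $\rho_{B,p}$ is finite. Thus $\pfr(\Acal\times B)\cong\pfr(\Acal)$. By Proposition~\ref{prop rank}, the semisimple Lie algebras $\hfr_\ell(\Acal\times B)$ and $\hfr_\ell(\Acal)$ have the same rank. Hence the surjection between them is an isomorphism.
\end{proof}

\section{Morphisms between Igusa varieties}\label{sect morphisms}

We now prove Theorem~\ref{thm morphisms}. Composing $f$ with a power of Frobenius changes $f^\ast\Acal_2$ only by an isogeny. So in both cases we obtain a smooth geometrically connected variety $U_0$ over a finite field, an \'etale morphism $U\to C_1$ and a dominant morphism $U\to C_2$. Let $A_1$ and $A_2$ be the two abelian schemes over $U_0$. By Proposition~\ref{prop big} we have $\hfr_\ell(A_i)=\gfr_{i,\QQ_\ell}$.

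For every $\ell\neq p$ the projection
\begin{equation}\label{eq graph}
 \hfr_\ell(A_1\times A_2)\to\hfr_\ell(A_1)
\end{equation}
is an isomorphism. In case (b) this is Theorem~\ref{thm infinite}. In case (a) we apply Theorem~\ref{thm finite} to the direct image of $V_\ell A_2$ along the given tame cover, which is semisimple and tame.

\subsection{Shimura varieties of Hodge type}
By \eqref{eq graph}, $\hfr_\ell(A_1\times A_2)$ is the graph of a surjection $\gfr_{1,\QQ_\ell}\to\gfr_{2,\QQ_\ell}$. Let $\theta_\ell$ be the corresponding surjection of adjoint groups. As the graph is normalised by $\pi_1(U_0)$, the map $\theta_\ell$ is compatible with the two arithmetic monodromy representations.

The same construction works at $p$. The Dieudonn\'e isocrystal of an abelian scheme $D$ over $U_0$ is overconvergent (\cite{Ete}). The Lie algebra of its geometric monodromy group is a sub-$F$-isocrystal $\hfr_p(D)$ of its endomorphisms. It is semisimple and has the same dimension as $\hfr_\ell(D)$ by \cite[Thm.~1.2.1, \S~3]{DA}. The crystalline Tate tensors are overconvergent by \cite[Thm.~5.3]{Ked1}, so $\hfr_p(A_i)$ is contained in the $F$-isocrystal attached to $\gfr_i$, and hence equals it. Comparing dimensions once more, $\hfr_p(A_1\times A_2)$ is the graph of a surjection of $F$-isocrystals in Lie algebras. Its fibre at a $k$-point gives a surjection $\theta_p\colon G_{1,L}^\ad\to G_{2,L}^\ad$ which intertwines $\Ad(b_1)\sigma$ and $\Ad(b_2)\sigma$. Its geometric conjugacy class does not depend on the point, since $U$ is connected.

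Over an algebraically closed field of characteristic zero there are finitely many conjugacy classes of surjections $G_1^\ad\to G_2^\ad$. Each is determined by the map which it induces on semisimple conjugacy classes. Indeed, this map determines the kernel, and an automorphism fixing all semisimple classes is inner.

For a closed point $x\in U_0$, Proposition~\ref{prop Kisin} provides elements $\gamma_{i,x}\in G_i(\QQ)$. Every $\theta_\ell$, as well as $\theta_p$, sends the class of $\gamma_{1,x}^\ad$ to that of $\gamma_{2,x}^\ad$. The former classes are Zariski dense by Chebotarev's theorem. Hence $\theta_p$, the $\theta_\ell$ and all their Galois conjugates lie in a single conjugacy class $\theta$. Its kernel is defined over $\QQ$, so it is trivial if $G_1^\ad$ is $\QQ$-simple. This includes case (a). If $f$ is birational in case (b), we apply the result to $f^{-1}$ and compare dimensions. This proves (1).

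In the situation of (2), write $\theta_\ell=\Ad(g)$ with $g\in G(\Qbar_\ell)$. The two arithmetic representations satisfy $\rho_2=z\cdot g\rho_1g^{-1}$ for a continuous character $z\colon\pi_1(U_0)\to Z(\Qbar_\ell)$. At the Frobenius of $x$, the image of $z$ in $G^\ab=G/G^\der$ is that of $\gamma_{2,x}\gamma_{1,x}^{-1}$. This rational point lies in the maximal compact subgroup of $G^\ab(\AA_f)$; at $p$ this holds because both Newton points have the same image in $G^\ab$, determined by the Hodge cocharacter. For a datum of Hodge type, $G^\ab(\QQ)$ is discrete in $G^\ab(\AA_f)$, so these points lie in a finite group. Thus $z$ has finite order, and $V_\ell A_1\cong V_\ell A_2$ over a finite \'etale cover of $U_0$. Zarhin's theorem gives (2).

\subsection{The Siegel moduli space}
Let $G_i=\GSp_{2g_i}$. By (1) we have $g_1=g_2=g$, and $\theta$ is the class of the identity since the adjoint group has no outer automorphisms. By (2) there is an isogeny $A_1\to A_2$ over an algebraic closure $\Omega$ of the function field of $U$. In particular the Newton polygons agree. As $\hfr_\ell(A_1)=\mathfrak{sp}_{2g}$, we have $\End(A_{1,\Omega})=\ZZ$. So the isogeny respects the polarisations up to a positive rational factor.

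Consider the limit of $\Jscr_\infty^\perf$ over all levels prime to $p$. By \cite[\S~4.3]{CS} it depends only on the Newton polygon, and its $\Omega$-points are the polarised abelian varieties up to isogeny, together with trivialisations of the rational Tate module away from $p$ and of the Barsotti-Tate group up to isogeny. The group $\GSp_{2g}(\AA_f^p)\times J_b(\QQ_p)$ acts transitively on these trivialisations. Hence one of its elements maps a lift of the geometric generic point $\eta$ of $V_1$ to a lift of $f(\eta)$. In other words, this element induces $f$. This proves (3). \qed

\end{document}
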